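\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amsthm,amssymb,mathrsfs,enumitem}
\usepackage[letterpaper,margin=1.05in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\A}{{\mathbb A}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Gm}{{\mathbf G}_m}
\newcommand{\OO}{{\mathscr O}}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\fc}{{\mathfrak c}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\fn}{{\mathfrak n}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Sym}{\operatorname{Sym}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{thmintro}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remintro}[thmintro]{Remark}
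\numberwithin{equation}{section}

\begin{document}
\title{{\bf Monogenic covers and set-theoretic complete intersections}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Murthy asked whether every local complete intersection in affine space is a set-theoretic complete intersection. Over an algebraically closed field, we show that the answer is affirmative once two variables are adjoined: a local complete intersection in $\A^n$, of any dimension and codimension, is a set-theoretic complete intersection in $\A^{n+2}$. No new variables are needed if the conormal bundle has a trivial summand of rank two. Along the way we use rational $\A^1$-homotopy theory to show that, over an algebra in which every monic polynomial has a root, every vector bundle is a sum of line bundles.
\end{abstract}

\begin{footnotesize}
\setcounter{tocdepth}{2}
\tableofcontents
\end{footnotesize}

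\section{Introduction}
A closed subscheme $Y\subset\A^n$ of pure codimension $c$ is a \emph{set-theoretic complete intersection} if its underlying set is the zero locus of $c$ polynomials. In 1975, M.~P.~Murthy asked whether every local complete intersection, and in particular every smooth subvariety, has this property \cite[p.~206]{Murthy}.

The answer is affirmative for curves, by work of Ferrand, Szpiro and Mohan Kumar \cite{Ferrand,Szpiro,MK}, and for subschemes with trivial conormal bundle, by a theorem of Boraty\'nski \cite{Bor78}. Bloch, Murthy and Szpiro treated certain surfaces, including those in $\A^4$ over $\overline{\mathbb F}_p$ \cite{BMS}; see \cite{MZ} for recent extensions. In arbitrary positive dimension, Lyubeznik showed that $n-1$ equations suffice \cite{Lyubeznik}. The classical strategy is to thicken $Y$ until its conormal bundle becomes trivial. Ferrand's thickening uses a rank one quotient of the conormal bundle, and it changes the class of that bundle only by line bundles. It is therefore not clear that the strategy can succeed in higher dimensions, even if one may enlarge the ambient space.

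We settle this stable form of Murthy's question. The number of variables that must be adjoined is independent of $Y$.

\begin{thmintro}[See Theorem~\ref{thm:stable}]
\label{intro:stable}
Suppose $k$ is an algebraically closed field and $Y\subset\A^n_k$ is a local complete intersection of pure codimension. Then $Y\times\{0\}$ is a set-theoretic complete intersection in $\A^{n+2}_k$.
\end{thmintro}

The two new variables serve only to provide trivial normal directions, and Theorem~\ref{intro:stable} is a special case of the following result.

\begin{thmintro}[See Theorem~\ref{thm:conormal}]
\label{intro:conormal}
Suppose $k$ is an algebraically closed field. A local complete intersection of pure codimension in $\A^n_k$ whose conormal bundle has a trivial summand of rank two is a set-theoretic complete intersection.
\end{thmintro}

\begin{remintro}
Nothing is assumed about the complementary summand, and the dimension $d$ of $Y$ may be arbitrarily large compared with its codimension. By Serre's splitting theorem the hypothesis is automatic if $n\geq 2d+2$. We do not answer Murthy's original question for embeddings whose conormal bundle has no such summand.
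\end{remintro}

Boraty\'nski showed that, for smooth $Y$, Murthy's question is a question about the zero section of the normal bundle \cite{Bor86}. Accordingly, for a vector bundle $N$ of rank $c$ on an affine scheme, we construct $c+2$ functions on the total space of $N\oplus\OO^2$ that cut out the zero section set-theoretically in a neighborhood of it. We first solve this problem on a finite cover of a special kind and then descend the solution.

The covers are obtained by repeatedly adjoining a root of a monic polynomial. In the limit one obtains an \emph{absolutely integrally closed} ring, and Section~\ref{s:aic} analyzes vector bundles over such rings.

\begin{thmintro}[See Theorem~\ref{thm:aic}]
\label{intro:aic}
Suppose $R$ is an absolutely integrally closed algebra over an algebraically closed field, and $N$ is a vector bundle of rank $c$ over $R$.
\begin{enumerate}[noitemsep,topsep=1pt]
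\item The bundle $N$ is a direct sum of line bundles.
\item There is a polynomial map $N\oplus R\to R^{c+1}$ that is a composite of linear isomorphisms and of maps raising a line summand to a positive power.
\end{enumerate}
\end{thmintro}

\begin{remintro}
The usual splitting principle does not suffice here, because our descent argument handles only one monic equation at a time. The homotopical input to Theorem~\ref{intro:aic} is the theorem of Asok, Fasel and Hopkins that $\A^j\setminus 0$ is rationally a motivic Eilenberg--Mac Lane space \cite{AFH}. In Section~\ref{s:rational} we use it to turn identities in rational Chow rings into bounds on numbers of generators.
\end{remintro}

Section~\ref{s:descent} contains the descent argument. We arrange that the equations on the cover restrict, on a hyperplane $x=0$, to equations defined over the base. The sheets of the cover can then be spread out along lines through the origin of the $(t,x)$-plane, and the equations belonging to the different sheets merge into a single system. This accounts for the two variables. The applications to ideals are in Section~\ref{s:applications}.

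\subsubsection*{Preliminaries/Notation}
The field $k$ is algebraically closed, of arbitrary characteristic, and all rings are commutative $k$-algebras. A vector bundle over a ring $R$ is a finitely generated projective module of constant rank. Tensor products of line bundles are written multiplicatively.

If $s$ is an element of a vector bundle $E$, we write $(s)$ for the image of $s\colon E^\vee\to R$ and $V(s)$ for its zero locus. We call $s$ \emph{unimodular modulo} an ideal $I$ if $(s)+I=R$; if $E$ has rank one we also say that $s$ is a \emph{unit modulo} $I$. A line bundle $L$ is generated by $j$ elements if and only if $L^{\oplus j}$ has a unimodular element.

A \emph{polynomial map} $w\colon E\to E'$ is an element of $\Sym(E^\vee)\otimes E'$. Its components generate an ideal $(w)\subset\Sym(E^\vee)$. We write $\fm$ for the ideal of the zero section.

\section{Rationalization and generators of line bundles}
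\label{s:rational}
In Section~\ref{ss:powers} we show that the rational vanishing of $c_1(L)^j$ forces a power of $L$ to have $j$ generators. Section~\ref{ss:universal} applies this to two universal examples. The rest of the paper uses homotopy theory only through these two applications.

\subsection{Powers of line bundles}
\label{ss:powers}
We use the following results, in which $j\geq2$.
\begin{enumerate}[label=(\alph*),noitemsep,topsep=1pt]
\item Self-maps of $\A^j\setminus0\simeq\Sigma^{j-1}\Gm^{\wedge j}$ are classified up to $\A^1$-homotopy by their degree in $GW(k)=\Z$ \cite[Corollary 6.43 and Theorem 7.20]{Morel}.
\item A generator of $H^{2j-1,j}(\A^j\setminus0,\Z)$ defines a map $\A^j\setminus 0\to K(\Z(j),2j-1)$ that is an isomorphism on rational $\A^1$-homology \cite[Theorem 5.3.3]{AFH}.
\item A map of $\A^1$-simple spaces that is an isomorphism on $\A^1$-homology is an $\A^1$-weak equivalence \cite[Theorem 4.2.2]{AFH}; see also \cite{ABH}.
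\item If $X$ is smooth and affine, then $[X,BGL_r]_{\A^1}$ is the set of isomorphism classes of rank $r$ vector bundles on $X$ \cite[Theorem 1]{AHW}.
\end{enumerate}

\begin{prop}
\label{prop:powers}
Suppose $X$ is a smooth affine $k$-scheme, $L$ is a line bundle on $X$, and $j\geq 1$. If $c_1(L)^j=0$ in $CH^j(X)_\Q$, then some positive power of $L$ is generated by $j$ elements.
\end{prop}

\begin{proof}
The case $j=1$ is clear, so assume $j\geq2$. Raising coordinates to the $e$-th power defines an endomorphism $[e]$ of the $\A^1$-fiber sequence $\A^j\setminus0\to\PP^{j-1}\to B\Gm$. The colimit along $[2],[3],[4],\ldots$ is a fiber sequence
\[
\mathscr S\longrightarrow\mathscr P\longrightarrow K(\Q(1),2).
\]
Let $\mathscr F$ be the fiber of the $j$-th power operation $K(\Q(1),2)\to K(\Q(j),2j)$. Each $[e]$ acts invertibly on the rational motivic cohomology of $\PP^{j-1}$, so $H^{2j,j}(\mathscr P,\Q)=H^{2j,j}(\PP^{j-1},\Q)=0$. Hence there is a map $\mathscr P\to\mathscr F$ over $K(\Q(1),2)$. We claim that the induced map of fibers $\phi\colon\mathscr S\to K(\Q(j),2j-1)$ is an equivalence.

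The cofiber of $\PP^{j-1}\to B\Gm$ is the Thom space of $\OO(1)^{\oplus j}$, and the Thom class is the only rational class on it that restricts to $c_1^j$. Therefore $\phi$ restricts to a generator on the first copy of $\A^j\setminus0$. By (a), $[e]$ acts on the reduced $\A^1$-homology of $\A^j\setminus 0$ as multiplication by $e^j$. The reduced $\A^1$-homology of $\mathscr S$ is thus the rationalization of that of $\A^j\setminus0$. The reduced $\A^1$-homology of $K(\Q(j),2j-1)$ is likewise the rationalization of that of $K(\Z(j),2j-1)$, since this holds stalkwise before $\A^1$-localization. By (b), $\phi$ is an isomorphism on $\A^1$-homology. The space $\A^j\setminus 0$ is $\A^1$-simply connected for $j\geq3$ and equivalent to $SL_2$ for $j=2$, so the source and target of $\phi$ are $\A^1$-simple. The claim follows from (c).

As $K(\Q(1),2)$ is connected, $\mathscr P\simeq\mathscr F$. The hypothesis now says that $c_1(L)$ lifts to $\mathscr P$. Since $X$ is a compact object, there is a map $X\to\PP^{j-1}$ in the $\A^1$-homotopy category along which $\OO(1)$ pulls back to some $L^e$ with $e\geq1$. The bundle $\OO(1)^{\oplus j}$ has a nowhere vanishing section, so its classifying map lifts to $BGL_{j-1}$. By (d), $(L^e)^{\oplus j}$ has a unimodular element.
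\end{proof}

\subsection{Two universal examples}
\label{ss:universal}
A vector bundle of given rank with a given number of generators is pulled back from a variety of idempotent matrices. These varieties are smooth and affine.

\begin{lem}
\label{lem:twobundles}
Let $A,M$ be line bundles over a ring $R$, and let $i,i',j\geq1$. Suppose that
\[
A\oplus M\qquad\text{and}\qquad A^{i^j}M^{i'^j}\oplus(AM)^{\oplus(j-1)}
\]
have unimodular elements. Then some positive power of $A^iM^{i'}$ is generated by $j$ elements.
\end{lem}

\begin{proof}
For a vector bundle $E$, the scheme of pairs $(v,v^*)\in E\oplus E^\vee$ with $v^*(v)=1$ is smooth and affine over the base. So the data are pulled back from a smooth affine variety, and we may work there. Put $\alpha=c_1(A)$ and $\beta=c_1(M)$. The top Chern classes of the two bundles vanish, so $\alpha\beta=0$ and
\[
(i\alpha+i'\beta)^j=i^j\alpha^j+i'^j\beta^j=(i^j\alpha+i'^j\beta)(\alpha+\beta)^{j-1}=0 .
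\]
Now apply Proposition~\ref{prop:powers}.
\end{proof}

For $r\geq1$, let $Q$ be the quadric $\sum_{i=0}^r a_ib_i=1$. Grade $k[Q]$ by $\deg a_i=1$ and $\deg b_i=-1$.

\begin{lem}
\label{lem:positivepair}
There is a unimodular pair $\mathcal G\in k[Q]^2$ all of whose nonzero homogeneous components have positive degree.
\end{lem}

\begin{proof}
The quotient $J=Q/\Gm$ is smooth and affine of dimension $2r$. We have $k[Q]=\bigoplus_{i\in\Z}L^i$, where $L$ is the line bundle on $J$ generated by the $a_i$. For $h\geq1$ put $M=L^h$; it too has $r+1$ generators. In $K_0(J)$,
\[
M+M^{-1}-2=(L-1)\cdot(1+L+\cdots+L^{h-1})(1-L^{-h}).
\]
The product of the last two factors has rank zero. By the theorems of Serre and Forster, it equals $[E]-2r$ for a bundle $E$ of rank $2r$ with $4r$ generators. Bass's cancellation theorem then gives an isomorphism
\begin{equation}
\label{eq:iso}
M\oplus M^{-1}\oplus E\oplus L^{\oplus 2r}\cong\OO^{2r+2}\oplus(L\otimes E).
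\end{equation}

Let $W$ parametrize three idempotent matrices defining bundles $L,M,E$ with these ranks and numbers of generators, together with an isomorphism \eqref{eq:iso}. It is smooth and affine, and it does not depend on $h$. Comparing second Chern characters gives $c_1(M)^2=c_1(L)c_1(E)$ in $CH^2(W)_\Q$. Hence $c_1(M)^2$ vanishes rationally on the $\Gm$-torsor $\Spec\bigoplus_iL^i$ over $W$. By Proposition~\ref{prop:powers} there are $e,e'\geq 1$ such that, on this torsor, $M^e$ is generated by two elements of $\bigoplus_{|i|\leq e'}M^eL^i$.

Take $h>e'$ and pull back along the resulting map $J\to W$. We obtain a unimodular pair in $k[Q]$ with components of degree at least $eh-e'>0$.
\end{proof}

\section{Vector bundles over absolutely integrally closed rings}
\label{s:aic}
This section proves Theorem~\ref{intro:aic}. Section~\ref{ss:patching} gives a patching lemma and shows that the Picard groups in question are rational vector spaces. Section~\ref{ss:words} constructs divisors with prescribed normal bundle and uses them to treat line bundles. Section~\ref{ss:splitting} uses the same divisors to split bundles of higher rank.

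\subsection{Patching and Picard groups}
\label{ss:patching}
A \emph{tower} over $R$ is an algebra $R[t_1,\ldots,t_p]/(P_1,\ldots,P_p)$, where $P_i\in R[t_1,\ldots,t_i]$ is monic of positive degree in $t_i$. The ring $R$ is \emph{absolutely integrally closed} (a.i.c.) if every monic polynomial of positive degree has a root in $R$. Equivalently, every tower over $R$ has an $R$-algebra map to $R$. Quotients and localizations of a.i.c.\ rings are a.i.c. Every ring has an a.i.c.\ extension that is a filtered union of towers. These rings are usually very far from being domains.

The first lemma is a version of a classical device for producing units among algebraic integers.

\begin{lem}
\label{lem:units}
Suppose $R$ is a.i.c., $I$ is an ideal and $s\in R$. If some positive power of $s$ is congruent modulo $I$ to a unit of $R$, then so is $s$. In particular, roots of unity in $R/I$ lift to units of $R$.
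\end{lem}

\begin{proof}
Write $g=s^e+y$ with $g$ a unit and $y\in I$. Since $(s,y)^{e-1}=R$, there are $c_1,\ldots,c_e$ with $\sum_l c_ls^{e-l}y^{l-1}=1$. Factor $T^e+c_1T^{e-1}+\cdots+c_e=\prod_l(T+\tau_l)$. Then $g=\prod_l(s+\tau_ly)$, so $s+\tau_1y$ is a unit.
\end{proof}

The next proof uses the dilation argument from Quillen's patching theorem \cite{Quillen}.

\begin{lem}
\label{lem:patching}
Suppose $R$ is a.i.c., $a+f=1$ in $R$, $Z$ is an affine $R$-scheme of finite presentation, and $\beta_0\in Z(R_f)$. Assume that, for every a.i.c.\ $R_a$-algebra $R'$ and every ideal $I'$ modulo which $f$ is invertible, the image of $\beta_0$ in $Z(R'/I')$ lifts to $Z(R')$. Then $Z(R)\neq\emptyset$.
\end{lem}

\begin{proof}
Embed $Z$ in an affine space, with finitely many equations $g$. Write $\beta_0=b/f^p$, where $b$ is a vector over $R$. Apply the hypothesis to an a.i.c.\ union of towers over $R_a[u]$ and the ideal $(1-uf)$. This gives a tower $R''$ over $R_a[u]$ and a point $\beta\in Z(R'')$ congruent to $bu^p$ modulo $1-uf$.

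After multiplying the generators of the tower by powers of $a$, we have $R''=S_a$ for a tower $S$ over $R[u]$. Thus $\beta=bu^p+a^{-\nu}(1-uf)\gamma$ for some $\nu$ and some vector $\gamma$ over $S$. Put
\[
S'=S[X]/(1-uf-a^\nu X),
\]
so that $S'_a=R''$. Since $g(bu^p)\in(1-uf)R[u]$, we can write $g(bu^p+X\gamma)=Xg'$ in $S'$. This element vanishes in $R''$. There $X$ is not a zero divisor, because $R''$ is free over $R_a[u]$. So $a^{\nu'}g'=0$ in $S'$ for some $\nu'$, which we take to work for all $g$.

Send $u$ to $1+a+\cdots+a^{\nu+\nu'-1}$ and extend to an $R$-algebra map $S\to R$. Then $1-uf$ goes to $a^{\nu+\nu'}$, so the map extends to $S'$ by $X\mapsto a^{\nu'}$. The image of $bu^p+X\gamma$ lies in $Z(R)$.
\end{proof}

We shall argue several times by \emph{induction on a trivializing cover}. A bundle is trivial on open sets $D(f_1),\ldots,D(f_p)$ with $\sum f_i=1$. If $f=f_p$ and $a=1-f$, then the bundle is trivial over $R_f$, and over $R_a$ it has such a cover with $p-1$ members. The absence of torsion in the next result is closely related to Gabber's vanishing theorems for the \'etale cohomology of a.i.c.\ rings \cite{Gabber}; we give a direct proof.

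\begin{prop}
\label{prop:pic}
Suppose $R$ is a.i.c.
\begin{enumerate}[noitemsep,topsep=1pt]
\item The group $\Pic(R)$ is uniquely divisible, so $L^q$ is defined up to isomorphism for $q\in\Q$.
\item If $L_1\oplus\cdots\oplus L_p$ has a unimodular element, then so does $L_1^{q_1}\oplus\cdots\oplus L_p^{q_p}$ for all $q_i\in\Q$. In particular, if $L$ is generated by $j$ elements, then so is every $L^q$.
\end{enumerate}
\end{prop}

\begin{proof}
Suppose $L^e$ has a generator $g$. By induction on a trivializing cover we may assume that $L$ is trivial over both $R_a$ and $R_f$. Units have $e$-th roots, so $L_f$ has a generator $\beta_0$ with $\beta_0^e=g$. By Lemma~\ref{lem:units}, the scheme of generators of $L$ satisfies the hypothesis of Lemma~\ref{lem:patching}. Hence $L$ is trivial, and $\Pic(R)$ is torsion-free.

Now let $L$ be arbitrary. By the same induction, $L_f$ has a generator $g$ and $L_a\cong M^e$ for some line bundle $M$ over $R_a$. Over $R_{af}$ the bundle $M$ is torsion, hence trivial, and so it has a generator with $e$-th power $g$. Gluing $M$ to $R_f$ along this generator gives an $e$-th root of $L$.

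For (2), let $(s_1,\ldots,s_p)$ be unimodular. Then $L_1$ is trivial modulo $(s_2,\ldots,s_p)$, and by (1) so is $L_1^{q_1}$. Replace $s_1$ by a lift of a generator, and repeat with the other summands.
\end{proof}

\subsection{Words and divisors with prescribed normal bundle}
\label{ss:words}

\begin{defn}
A \emph{word} is a polynomial map that is a composite of linear isomorphisms and \emph{power maps}
\[
L\oplus E\longrightarrow L^q\oplus E,\qquad (y,v)\longmapsto(y^q,v),
\]
where $L$ is a line bundle and $q\geq1$ is an integer. Its \emph{multiplicity} $\mu$ is the product of the exponents $q$. For line bundles $L,L'$ over $R$, we write $L\rightsquigarrow L'$ if there is a word $L\oplus R\to L'\oplus R$.
\end{defn}

A word $w$ is finite locally free of degree $\mu$, its components have degree at most $\mu$, and
\begin{equation}
\label{eq:word}
\fm^\mu\subset(w)\subset\fm .
\end{equation}
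These assertions are clear for power maps and pass to composites. The relation $\rightsquigarrow$ is transitive.

If $A\oplus M$ has a unimodular element, then so does $A\oplus M^2$. Therefore
\begin{equation}
\label{eq:ferrand}
AM\oplus R\cong M\oplus A\longrightarrow M^2\oplus A\cong AM^2\oplus R
\end{equation}
shows that $AM\rightsquigarrow AM^2$. This is Ferrand's doubling \cite{Ferrand}, applied to a zero section.

\subsubsection*{Divisors with prescribed normal bundle}
Let $R$ be a.i.c. Fix line bundles $N,K$, an element $s\in N$, an ideal $\fc$, and an element $a\in1+(s)$. Let $R_0\subset R_a$ consist of the elements whose image in $R_a/\fc_a$ is algebraic over $k$. The ring $R_0$ is integrally closed in $R_a$, so it is a.i.c. Its quotient $R_0/\fc_a$ is a union of finite $k$-algebras.

The following lemma finds, inside $V(s)$, a divisor with normal bundle $K$ that agrees with $V(s)$ up to torsion along $V(\fc)$.

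\begin{lem}
\label{lem:key}
Suppose $N_a$ and $K_a$ are extended from line bundles $N_0$ and $K_0$ over $R_0$ with $N_0^2\rightsquigarrow K_0$. Fix an isomorphism $\iota\colon K_0/\fc_aK_0\to N_0/\fc_aN_0$. Then there are a line bundle $M$ over $R$, an element $m\in M$ with $V(m)\subset V(s)$ as sets, a generator $\theta_0$ of $KM^{-1}$ modulo $(m)$, an integer $e\geq1$, and a generator $\varphi$ of $(NM^{-1})^e$ modulo $\fc$, such that
\[
m^e\varphi\equiv s^e\pmod{\fc},\qquad \varphi\equiv(\iota\theta_0)^e\pmod{\fc+(m)}.
\]
\end{lem}

\begin{proof}
Let $w=(w_1,w_2)\colon N_0^2\oplus R_0\to K_0\oplus R_0$ be a word of multiplicity $\mu$, and put $e=2\mu$. We first normalize $w$ modulo $\fc_a$. Write $w=g_p\pi_p\cdots g_1\pi_1g_0$, where the $\pi_i$ are power maps and the $g_i$ are isomorphisms between sums of two line bundles. Over $R_0/\fc_a$, line bundles are trivial and $SL_2$ is generated by elementary matrices. Elementary automorphisms of a sum of two line bundles lift to $R_0$. So we may modify the $g_i$ until, modulo $\fc_a$, the last is antidiagonal and the others are diagonal. In bases compatible with $\iota$ we then have
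\[
w(y,t)\equiv(\lambda_1t,\ \lambda_2y^\mu)\pmod{\fc_a}
\]
for units $\lambda_1,\lambda_2$. Composing with a lift of $\operatorname{diag}(\kappa,\kappa^{-1})$ multiplies $\lambda_1^e\lambda_2$ by $\kappa^{e-1}$. Hence we may assume $\lambda_1^e\lambda_2=-1$.

The polynomial $t^e+w_2(s^2,t)$ is monic in $t$. Choose a root $t\in R_a$, and put
\[
\sigma=w_1(s^2,t)\in K_a,\qquad J=(w(s^2,t))\subset R_a .
\]
By \eqref{eq:word}, $V(J)=V(s,t)$. This is a closed subset of $V(s)$, and $V(s)\subset D(a)$, so it is closed in $\Spec R$. Also by \eqref{eq:word}, $w_2(s^2,t)=-t^{2\mu}\in J^2$, whence $J=(\sigma)+J^2$. By Nakayama's lemma, $J=(\sigma)$ on an open neighborhood $U_1\subset D(a)$ of $V(J)$.

Let $U_0=\Spec R\setminus V(J)$. Define $(M,m)$ by gluing $(K,\sigma)$ on $U_1$ to $(\OO,1)$ on $U_0$. Let $\theta_0$ be the identification of $M$ with $K$ on $U_1$, so that $\theta_0m=\sigma$ there.

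On $V(\fc)\cap D(a)$ we have $t^e=-\lambda_2s^e$ and $\sigma=\lambda_1t$ in the chosen bases, so $(\iota\sigma)^e=s^e$. Moreover $V(J)$ and $V(s)$ have the same intersection with $V(\fc)$. Thus $s^e/m^e$ is a unit on $U_0\cap V(\fc)$. It agrees on the overlap with the unit $(\iota\theta_0)^e$ on $U_1\cap V(\fc)$, and the two glue to give $\varphi$.
\end{proof}

\subsubsection*{Words between line bundles}

\begin{prop}
\label{prop:lines}
If $R$ is a.i.c., then $L\rightsquigarrow L'$ for any two line bundles $L,L'$ over $R$.
\end{prop}

\begin{proof}
We show that $L\rightsquigarrow R$ and $R\rightsquigarrow L$ by induction on the number of generators of $L$, for all a.i.c.\ rings at once. One generator presents no problem. Suppose the assertion holds for $j\geq1$ generators and $L$ has $j+1$.

Let $q\in\{2,\frac12\}$, and put $N=L^{1/(1-q^j)}$ and $K=L$. By Proposition~\ref{prop:pic}, $N$ has generators $s,u_1,\ldots,u_j$. Put $\fc=(u_2,\ldots,u_j)$, and choose $a\in(u_1,\ldots,u_j)$ with $a\in1+(s)$. Over $R_a$ write $\sum_l u_lu_l^*=1$ with $u_l^*\in N_a^{-1}$, and let $\epsilon=1-u_1u_1^*\in\fc_a$. Replacing $u_1^*$ by $(1+\epsilon)u_1^*$ and the other $u_l^*$ by $\epsilon u_l^*$ preserves this relation. The idempotent matrix $(u_iu_l^*)$ is now constant modulo $\fc_a$, so it has entries in $R_0$.

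Thus $N_a$ is extended from a line bundle $N_0$ with $j$ generators, and $K_a$ is extended from $K_0=N_0^{1-q^j}$. By Proposition~\ref{prop:pic} and the inductive hypothesis, $N_0^2\rightsquigarrow R_0\rightsquigarrow K_0$. Let $(M,m)$ be given by Lemma~\ref{lem:key}, for any choice of $\iota$, and put $A=LM^{-1}$.

Since $A$ is trivial modulo $(m)$, the bundle $A\oplus M$ has a unimodular element. Modulo $\fc$ we have $M\cong N$, so $AM^{q^j}=LM^{q^j-1}$ is trivial modulo $\fc$. Hence $AM^{q^j}\oplus N^{\oplus(j-1)}$ has a unimodular element. By Proposition~\ref{prop:pic}(2), the hypotheses of Lemma~\ref{lem:twobundles} hold with $(i,i')=(1,2)$ if $q=2$, and with $(i,i')=(2,1)$ if $q=\frac12$. It follows that $AM^q$ is generated by $j$ elements.

For $q=2$, \eqref{eq:ferrand} and the inductive hypothesis give $L=AM\rightsquigarrow AM^2\rightsquigarrow R$. For $q=\frac12$, the bundle $A\oplus M^{1/2}$ has a unimodular element, and they give $R\rightsquigarrow AM^{1/2}\rightsquigarrow AM=L$.
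\end{proof}

\subsection{The splitting theorem}
\label{ss:splitting}

\begin{prop}
\label{prop:relative}
Suppose $R$ is a.i.c., $E$ is a nonzero sum of line bundles, and $v\in E$ is unimodular modulo an ideal $I$. Then there is a surjection $\pi$ from $E$ to a line bundle such that $\pi(v)$ is a unit modulo $I$.
\end{prop}

\begin{proof}
Write $E=\bigoplus_{i=1}^p L_i$ and $v=(s_i)$. Applying the case $p=2$ to $L_1\oplus L_2$ and the ideal $I+(s_3,\ldots,s_p)$ lowers $p$ by one. So we may assume $p=2$.

We use induction on the number $j$ of generators of $L_1$ modulo $I+(s_1)$. If $j=0$, then $s_1$ is a unit modulo $I$ and we are done. Otherwise let $u_1,\ldots,u_j\in L_1$ be such generators, and put $\fc=I+(u_2,\ldots,u_j)$. Both $u_1$ and $s_2$ are units modulo $\fc+(s_1)$. Hence there is $a\in1+(s_1)$ such that they are units over $R_a/\fc_a$.

Put $N=L_1$, $K=L_1L_2^{-1}$ and $s=s_1$. By Milnor patching, the generators $u_1$ and $u_1/s_2$ over $R_a/\fc_a$ descend $N_a$ and $K_a$ to $R_0$. By Proposition~\ref{prop:lines}, Lemma~\ref{lem:key} applies, with $\iota$ multiplication by $s_2$. Let $M,m,\theta_0,e,\varphi$ be the result, and put $L_1'=L_1M^{-1}$. This bundle is torsion modulo $\fc$, so it has a generator $\varphi_0$ modulo $\fc$ with $\varphi_0^e=\varphi$.

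Since $V(m)\subset V(s_1)$, the element $s_2$ is a unit modulo $\fc+(s_1m)$. Over $R/\fc$, choose $\bar\theta\in KM^{-1}$ with $\bar\theta s_2\equiv\varphi_0$ modulo $(s_1m)$. Then choose $\bar\eta\in M^{-1}$ with
\[
\bar\eta s_1+\bar\theta s_2=\varphi_0 .
\]
We lift $(\bar\eta,\bar\theta)$ to a unimodular pair over $R$.

Modulo $\fc+(m)$ we have $(\bar\theta s_2)^e=\varphi=(\theta_0s_2)^e$, so $\bar\theta/\theta_0$ is a root of unity. By Lemma~\ref{lem:units} it lifts to a unit of $R/(m)$. Hence $\bar\theta$ has a lift $\theta\in KM^{-1}$ that is a unit modulo $(m)$; equivalently, $m$ is a unit modulo $(\theta)$. Modulo $\fc+(\theta)$, the element $s_1$ is a unit and $(\bar\eta m)^es_1^e=m^e\varphi=s_1^e$. So $\bar\eta m$ is a root of unity there. By the same argument, $\bar\eta$ has a lift $\eta\in M^{-1}$ that is a unit modulo $(\theta)$.

The surjection $(\eta,\theta)\colon L_1\oplus L_2\to L_1'$ gives a new decomposition $E\cong L_1'\oplus L_2'$. In it, the first component of $v$ is $s_1'=\eta s_1+\theta s_2$. This is a unit modulo $\fc$. It is also a unit modulo $I+(m)$, where $s_1$ is nilpotent and $\theta,s_2$ are units. Consequently, modulo $I+(s_1')$ the element $m$ is a unit and $u_2,\ldots,u_j$ generate $L_1\cong L_1'$. The inductive hypothesis finishes the proof.
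\end{proof}

\begin{thm}
\label{thm:aic}
Suppose $R$ is a.i.c.\ and $N$ is a vector bundle of rank $c$ over $R$. Then $N$ is a sum of line bundles, and there is a word $N\oplus R\to R^{c+1}$.
\end{thm}

\begin{proof}
By induction on $c$, the first assertion follows if we find an idempotent endomorphism of $N$ of rank one. By induction on a trivializing cover, we may assume that $N_f$ is free and $N_a$ is a sum of line bundles, where $a+f=1$. Let $Z$ be the scheme of rank one idempotents of $N$, and let $\beta_0=v\otimes v^*$ be the projection onto a basis vector $v$ of $N_f$.

We check the hypothesis of Lemma~\ref{lem:patching}. Given $R'$ and $I'$, Proposition~\ref{prop:relative} provides a surjection $\pi\colon N_{R'}\to L$ such that $\pi(v)$ generates $L/I'L$. Lift the splitting $\pi(v)\mapsto v$ to a splitting $L\to N_{R'}$ of $\pi$. Then lift $\pi(v)v^*$ to a retraction of this splitting. The resulting idempotent lifts $\beta_0$. Hence $Z(R)\neq\emptyset$.

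For the second assertion, apply words $L\oplus R\to R^2$ from Proposition~\ref{prop:lines} to the line summands of $N$ one after another.
\end{proof}

\section{Descent of equations along towers}
\label{s:descent}
We now descend equations from a tower to its base. Section~\ref{ss:parameter} shows that a deformation parameter can be replaced by a high power of a coordinate. Section~\ref{ss:curves} constructs a family of curves adapted to a word. In Section~\ref{ss:hyperplane} we use these curves to produce equations whose restriction to a hyperplane is defined over the base, and then we descend them.

\subsection{Absorbing a parameter}
\label{ss:parameter}

\begin{defn}
A tuple $F$ of elements of an ideal $\fn$ in a Noetherian ring \emph{isolates} $\fn$ if $V(\fn)$ is open in $V(F)$.
\end{defn}

This holds if and only if $\fn^\mu\subset(F)+\fn^{\mu+1}$ for some $\mu$, and then the inclusion holds for all larger $\mu$. Every Noetherian local domain that is not a field is dominated by a discrete valuation ring. So it is also equivalent to require that every map to a discrete valuation ring that kills $F$ and sends $\fn$ into the maximal ideal kills $\fn$.

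\begin{lem}
\label{lem:absorb}
Let $S$ be a Noetherian ring, $x\in S$, and $\fa$ an ideal. Let $G$ and $H(\xi)$ be tuples of the same length over $S$ and $S[\xi]$. Suppose that $G$ isolates $\fa$, and that $\Phi=G+x^{-D}\xi H(\xi)$ isolates $(\fa,\xi)$ in $S_x[\xi]$. Then, for all large $h$, the tuple
\[
F=G+x^{h-D}H(x^h)
\]
isolates $(\fa,x)$ and is congruent to $G$ modulo $x$.
\end{lem}

\begin{proof}
Choose $\mu\geq 1$ and $D'\geq0$ such that, in $S$ and $S[\xi]$ respectively,
\[
\fa^\mu\subset(G)+\fa^{\mu+1},\qquad x^{D'}(\fa,\xi)^\mu\subset(x^DG+\xi H)+(\fa,\xi)^{\mu+1}.
\]
Let $h>D+\mu D'$. Consider a map from $S$ to a discrete valuation ring, with valuation $v$, that kills $F$ and satisfies $v(\fa),v(x)>0$. If it kills $x$, then it kills $G$ and hence $\fa$, as required.

Otherwise $\gamma=\min(v(\fa),hv(x))$ is finite. Since $v(G)\geq(h-D)v(x)$, the first inclusion gives $\mu\gamma\geq(h-D)v(x)$. Setting $\xi=x^h$ in the second inclusion gives $D'v(x)+\mu\gamma\geq(\mu+1)\gamma$, that is, $\gamma\leq D'v(x)$. These inequalities contradict the choice of $h$.
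\end{proof}

\subsection{A family of irreducible curves}
\label{ss:curves}
We need a Bertini theorem whose exceptional locus has large codimension. The proof adapts the point-counting method of Poonen and Slavov \cite{PS}.

\begin{lem}
\label{lem:bertini}
Let $n\geq2$, $\mu,e\geq 1$ and $D\geq2\mu+2e$. Let $\mathcal P$ be the space of $(n-1)$-tuples of polynomials of degree at most $D$ on $\A^n$. Let $\mathcal P'$ be the subspace involving only monomials of degree between $2\mu$ and $D-1$. In every coset of $\mathcal P'$, the tuples whose geometric zero locus contains two distinct irreducible curves form a set of codimension at least $e$.
\end{lem}

\begin{proof}
These tuples form a constructible subset of $\mathcal P$ over $\Z$. So the cosets violating the assertion form a constructible subset of $\mathcal P/\mathcal P'$ over $\Z$, and it suffices to consider a coset defined over a finite field.

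Choose a tuple uniformly from the $\mathbb F_q$-points of the coset, and let $X$ be the number of its zeros in $\mathbb F_q^n\setminus0$. Polynomials with monomials of the allowed degrees take arbitrary values at any $2e$ distinct nonzero points: use the $2\mu$-th power of a linear form times $2e-1$ affine linear functions. So $X$ is a sum of $2e$-wise independent indicator variables, and its mean is less than $q$. Expanding the $2e$-th central moment shows that it is $O(q^e)$. By Markov's inequality, $X\geq3q/2$ with probability $O(q^{-e})$.

Suppose the exceptional set has a component of codimension $e'$. After a finite extension of the field and a generically finite base change, the two curves are defined in families over a geometrically irreducible variety dominating this component. By the Lang--Weil estimates, for arbitrarily large $q$ we have $X\geq2q-O(q^{1/2})$ with probability at least a positive constant times $q^{-e'}$. Hence $e'\geq e$.
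\end{proof}

For the next two results, let $R$ be a finitely generated $k$-algebra, $E$ a vector bundle of rank $n\geq2$ over $R$, and $B$ a nonzero finitely generated $R$-algebra. Let $w=(w_1,\ldots,w_n)\colon E_B\to B^n$ be a word of multiplicity $\mu$. We regard the total space of $E_B$ as the open subset $x\neq0$ of $\operatorname{Proj}\Sym(E_B^\vee)[x]$.

\begin{lem}
\label{lem:curves}
There are forms $f_1,\ldots,f_{n-1}\in\Sym(E_B^\vee)[x]$ of a common degree $D$ with the following properties.
\begin{enumerate}[noitemsep,topsep=1pt]
\item The forms $f_i|_{x=0}$ come from forms $g_i$ over $R$ whose projective zero scheme $T_\infty$ is finite over $R$.
\item The projective zero scheme $\Gamma$ of the $f_i$ is flat over $B$, and its fibers are geometrically irreducible curves.
\item The scheme $T=V(w)$ is a relative Cartier divisor of degree $\mu$ on $\Gamma$. It is supported on the zero section, and $w_n$ is an equation for it in a neighborhood.
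\end{enumerate}
\end{lem}

\begin{proof}
Over a finitely generated $k$-algebra, a general section of a vector bundle avoids any constructible subset whose fiberwise codimension exceeds the dimension of the base. Vanishing on a projective variety of positive dimension imposes more than $D$ conditions on forms of degree $D$. So for $D\geq\dim R$ we can choose the $g_i$ successively with $T_\infty$ finite.

Take also $D\geq2\mu+2(\dim B+1)$. Let $f_i$ be the homogenization of $w_i+f_i'+g_i$, where $f_i'$ is a general polynomial over $B$ with terms of degree between $2\mu$ and $D-1$. Every fiber of $\Gamma$ meets $x=0$ in a finite set. So $\Gamma$ is a relative complete intersection of relative dimension one, and it is flat. Its fibers are geometrically irreducible by Lemma~\ref{lem:bertini}.

By \eqref{eq:word}, $f_i'+g_i\in(w)^2$. Nakayama's lemma shows that $f_1,\ldots,f_{n-1},w_n$ generate $(w)$ near the zero section. Since $T$ is finite locally free of degree $\mu$, this proves (3).
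\end{proof}

\subsection{Equations with a hyperplane section defined over the base}
\label{ss:hyperplane}

\begin{prop}
\label{prop:hyperplane}
There is an $(n+1)$-tuple $F$ in $\Sym(E_B^\vee)[x]$ that isolates $(E^\vee,x)$ and such that $F|_{x=0}$ comes from $\Sym(E^\vee)$.
\end{prop}

\begin{proof}
The first $n-1$ entries are the forms $f_i$ of Lemma~\ref{lem:curves}. We construct the last two in the graded ring $S=\Sym(E_B^\vee)[x]/(f_1,\ldots,f_{n-1})$. Put $\fa=E^\vee S$, and let $H=(T_\infty)_B$ be the divisor $x=0$ on $\Gamma$.

\medskip
\noindent\emph{Step 1: constants.} Put $r=\dim R+\dim B+2$. Take $\mathcal G$ as in Lemma~\ref{lem:positivepair}, and choose $\mathcal G^*\in k[Q]^2$ with $\det(\mathcal G,\mathcal G^*)=1$. We have $k[Q][a_0^{-1}]=k[\rho][z^{\pm1}]$, where $z=a_0$ and $\rho$ stands for the $2r$ variables $a_i/a_0$ and $a_0b_i$ with $i\geq1$. In these coordinates
\[
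\mathcal G\in z\,k[\rho,z]^2,\qquad z^p\mathcal G^*\in\gamma(\rho)+z\,k[\rho,z]^2
\]
for some $p\geq1$ and some nonzero $\gamma\in k[\rho]^2$. Let $e$ be the degree of $\gamma$. Choose $u\in k^{2r}$ at which the degree $e$ part of $\gamma$ takes a nonzero value $\gamma_0\in k^2$. Finally, choose an integer $\nu$ greater than four times the degrees of $\mathcal G$ and $\mathcal G^*$ in $\rho$.

\medskip
\noindent\emph{Step 2: a map to the quadric.} The degree of $\OO(1)$ on the fibers of $\Gamma$ is $\delta=D^{n-1}$. The line bundles
\[
\mathscr L=\OO(\mu(\nu+1))(-\delta\nu T),\qquad \mathscr L'=\OO(-\mu(\nu+1))(\delta(\nu+3)T)
\]
have fiber degrees $\mu\delta$ and $2\mu\delta$. The fibers are irreducible, so $\mathscr L$ and $\mathscr L'\mathscr L^{-1}$ are ample. Let $l$ be large enough for the applications of Serre's theorems below, and put $j=\mu(\nu+1)l$ and $\lambda=\delta l$.

On the affine scheme $T_\infty$ choose generators $a_i^\infty$ of $\OO(j)$ for $0\leq i\leq\dim R$, and sections $b_i^\infty$ of $\OO(-j)$ with $\sum a_i^\infty b_i^\infty=1$. Put $a_i^\infty=b_i^\infty=0$ for $\dim R<i\leq r$. These choices are made over $R$.

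The divisors $T$ and $H$ are disjoint, and $\mathscr L|_T$ is trivial by Lemma~\ref{lem:curves}(3). For $i\leq\dim R$, lift $a_i^\infty$ to $a_i\in H^0(\Gamma,\mathscr L^l)$, choosing $a_0$ to be a unit along $T$. For the remaining $\dim B+2$ indices, take general sections $a_i$ of the globally generated bundle $\mathscr L^l(-H)$. These have no common zero off $H$, so $a_0,\ldots,a_r$ generate $\mathscr L^l$.

Let $\mathscr K$ be the kernel of $(a_i)\colon\OO^{r+1}\to\mathscr L^l$. By the Koszul complex it is a quotient of a sum of copies of $\mathscr L^{-l}$. As $H^2$ of coherent sheaves vanishes on $\Gamma$, we get $H^1(\Gamma,\mathscr K\otimes\mathscr L'^l(-H))=0$. The local solutions of
\[
b_i\in\mathscr L'^l,\qquad b_i|_H=b_i^\infty,\qquad \textstyle\sum_i a_ib_i=1\in\OO(3\lambda T)
\]
form a torsor under $\mathscr K\otimes\mathscr L'^l(-H)$. Hence there is a global solution. The $a_i$ and $b_i$ define a morphism $\Spec S\setminus V(\fa)\to Q$.

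\medskip
\noindent\emph{Step 3: two equations for $V(\fa)$.} Let $S'$ be the localization of $S_x$ at $1+\fa S_x$. Let $y\in S'$ be the equation $w_n$ of $T$, regarded as an element of degree zero. It is not a zero divisor, and $(y)$ has the same radical as $\fa S'$. By Step 2,
\[
z\in y^{\nu\lambda}(S')^\times,\qquad \rho\in(y^{-3\lambda}S')^{2r}.
\]
By the choice of $\nu$, each homogeneous component of $\mathcal G$ pulls back to an element of $(yS')^2$. The component of degree $i\geq1$ therefore gives a pair of global sections of $\OO_\Gamma(ij)$ vanishing on $T$. Since $j$ is large, these lie in $S$. We obtain a pair $G=\mathcal G(a,b)$ with entries in $\fa$ and with $V(G)=V(\fa)$.

The restriction of $G$ to $H$ is $\mathcal G(a^\infty,b^\infty)$. In large degrees, $S/(x)$ and $\Sym(E^\vee)/(g_1,\ldots,g_{n-1})$ agree with the section rings of $H$ and $T_\infty$. So $G$ modulo $x$ comes from $\Sym(E^\vee)$.

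\medskip
\noindent\emph{Step 4: deforming $G$.} Put $\rho(\xi)=\rho+\xi y^{-4\lambda}u$. Then $y^{4\lambda}\rho(\xi)$ has entries in $S'[\xi]$ and is congruent to $\xi u$ modulo $y$. By the choice of $\nu$, the pairs
\[
G_1=\mathcal G(\rho(\xi),z),\qquad G_2=y^{4\lambda e}z^p\,\mathcal G^*(\rho(\xi),z)
\]
have entries in $S'[\xi]$, and modulo $y$ we have $G_1\equiv0$ and $G_2\equiv\xi^e\gamma_0$. Put $\Phi=G_1+\xi G_2$. Then
\[
\Phi|_{\xi=0}=G,\qquad \Phi\equiv\xi^{e+1}\gamma_0\pmod y,\qquad \det(\Phi,G_2)=y^{4\lambda e}z^p .
\]
The last expression is a unit times a power of $y$. Hence $(\fa,\xi)^{\mu'}\subset(\Phi)$ for some $\mu'$.

Replace the coefficients of the positive powers of $\xi$ in $\Phi$ by elements of $S_x$ congruent to them modulo $\fa^{\mu'+1}$. The new pair isolates $(\fa,\xi)$ in $S_x[\xi]$. Lemma~\ref{lem:absorb} gives a pair in $S$ that isolates $(\fa,x)$ and is congruent to $G$ modulo $x$. Lift it to a pair in $\Sym(E_B^\vee)[x]$ whose value at $x=0$ comes from $\Sym(E^\vee)$. Together with the $f_i$, this is the required tuple.
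\end{proof}

\subsubsection*{Descent}

\begin{thm}
\label{thm:zerosection}
Suppose $R$ is a finitely generated $k$-algebra and $N$ is a vector bundle of rank $c$ over $R$. Then there is a $(c+2)$-tuple in $\Sym(N^\vee)[t,x]$ that isolates $\fm=(N^\vee,t,x)$.
\end{thm}

\begin{proof}
We may assume $R\neq0$ and $c\geq1$. Write $v$ for the coordinate on $N$. By Theorem~\ref{thm:aic}, there is a word from $E=N\oplus R$ to a trivial bundle over some tower $R[t_1,\ldots,t_p]/(P_1,\ldots,P_p)$. Let $R_i$ be the completion of $R[t_1,\ldots,t_i]$ along $(P_1,\ldots,P_i)$, so that $R_0=R$. We prove the following statement by descending induction on $i$; the case $i=0$ is the theorem.
\begin{quote}
$(*_i)$\quad There is a $(c+2)$-tuple $F(v,t,x)$ over $R_i$ that isolates $\fm$ and such that $F(v,t,0)$ comes from a tuple $G(v,t)$ over $R$.
\end{quote}
Vector bundles and isomorphisms lift from the tower to $R_p$, so the word lifts. The lift is defined over a finitely generated $R$-subalgebra $B\subset R_p$. Proposition~\ref{prop:hyperplane} then gives $(*_p)$.

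Assume $(*_i)$ for some $i\geq1$, with $\fm^\mu\subset(F)+\fm^{\mu+1}$. Regard $P=P_i$ as a monic polynomial in $\tau=t_i$ over $R_{i-1}$, of degree $d$. We have $R_i/(P^{\mu+1})=R_{i-1}[\tau]/(P^{\mu+1})$. Reduce $F$ modulo $P^{\mu+1}$ and lift it to a tuple $\widetilde F(v,t,x;\tau)$ over $R_{i-1}[\tau]$ whose value at $x=0$ is still $G$. Then
\begin{equation}
\label{eq:approx}
\fm^\mu\subset(\widetilde F)+\fm^{\mu+1}+(P^{\mu+1}).
\end{equation}
Set $x=0$ and use that $R_{i-1}[\tau]/(P)$ is faithfully flat over $R_{i-1}$. This shows that $G$ isolates $(N^\vee,t)$ over $R_{i-1}$.

Now put
\[
S=\Sym(N^\vee_{R_{i-1}})[t,x],\qquad \bar P=x^dP(t/x),\qquad \fa=(N^\vee,\bar P),
\]
and
\[
\Phi=\widetilde F(v,\bar P,\xi;\,t/x)\in S_x[\xi]^{c+2}.
\]
The tuple $\Phi|_{\xi=0}=G(v,\bar P)$ has entries in $S$ and isolates $\fa$. Since $P(t/x)\in\fa S_x$, substituting in \eqref{eq:approx} shows that $\Phi$ isolates $(\fa,\xi)$. Lemma~\ref{lem:absorb} gives a tuple over $R_{i-1}$ that isolates $(\fa,x)=(N^\vee,t^d,x)$, and hence isolates $\fm$. Its value at $x=0$ is $G(v,t^d)$. This proves $(*_{i-1})$.
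\end{proof}

\section{Applications}
\label{s:applications}
It remains to pass from zero sections to ideals. We use Boraty\'nski's theorem \cite{Bor78} in the following form, which incorporates the Quillen--Suslin theorem: if $J$ is an ideal of $k[x_1,\ldots,x_n]$ and $J/J^2$ is generated by $c$ elements, then $J$ has the same radical as an ideal generated by $c$ elements.

\subsection{Set-theoretic complete intersections}
The first result contains Theorem~\ref{intro:conormal}.

\begin{thm}
\label{thm:conormal}
Let $I$ be an ideal of $A=k[x_1,\ldots,x_n]$. Suppose $I/I^2$ is a quotient of $P\oplus(A/I)^2$, where $P$ is a vector bundle of rank $c-2$ over $A/I$. Then $I$ has the same radical as an ideal generated by $c$ elements.
\end{thm}

\begin{proof}
Let $\widehat A$ be the $I$-adic completion of $A$. Lift $P$ to a vector bundle $\widehat P$ over $\widehat A$, and lift the given surjection to a map $\widehat P\oplus\widehat A^2\to I\widehat A$. The lift is surjective by Nakayama's lemma. It induces an $\widehat A$-algebra map $\Sym(\widehat P)[t,x]\to\widehat A$ that sends $\fm$ onto $I\widehat A$.

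The bundle $\widehat P$ is defined over a finitely generated $k$-algebra. So Theorem~\ref{thm:zerosection} gives a $c$-tuple $F$ in $\fm$ with $\fm^\mu\subset(F)+\fm^{\mu+1}$ for some $\mu$. Its image generates an ideal $\widehat J\subset I\widehat A$, and $I^\mu\widehat A\subset\widehat J$ by Nakayama's lemma. The preimage $J\subset A$ of $\widehat J$ satisfies $I^\mu\subset J\subset I$ and $J/J^2\cong\widehat J/\widehat J^2$. Thus $J/J^2$ is generated by $c$ elements, and Boraty\'nski's theorem applies.
\end{proof}

\begin{thm}
\label{thm:stable}
If $Y\subset\A^n_k$ is a local complete intersection of pure codimension $c$, then $Y\times\{0\}\subset\A^{n+2}_k$ is, as a set, the zero locus of $c+2$ polynomials.
\end{thm}

\begin{proof}
The conormal bundle of $Y\times\{0\}$ is the sum of the conormal bundle of $Y$ and a trivial bundle of rank two. Apply Theorem~\ref{thm:conormal}.
\end{proof}

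\begin{cor}
If $n\geq2d+2$, then every local complete intersection of pure dimension $d$ in $\A^n_k$ is a set-theoretic complete intersection.
\end{cor}

\begin{proof}
The conormal bundle has rank at least $d+2$. By Serre's splitting theorem it has a trivial summand of rank two.
\end{proof}

\end{document}
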